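\documentclass[12pt]{amsart}
\usepackage{amssymb,fullpage}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lm}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{ex}[thm]{Example}
\newcommand{\gt}{\mathfrak}
\newcommand{\q}{\gt q}
\newcommand{\s}{\gt s}
\newcommand{\p}{\gt p}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Fp}{\overline{\mathbb F}_p}
\newcommand{\cG}{\mathcal G}
\newcommand{\cA}{\mathcal A}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\newcommand{\un}{\underline}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\Der}{Der}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\trdeg}{tr.deg}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

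\begin{document}
\title{On the Gelfand--Kirillov problem for algebraic Lie algebras and seaweed subalgebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Gelfand--Kirillov conjecture predicts that the enveloping skew field $D(\q)$ of an algebraic Lie algebra $\q$ is a Weyl skew field. It is false in general, and the problem is to say when it is true. To every complex algebraic Lie algebra we attach a semisimple Lie algebra over a function field, called its core. We prove that $D(\q)$ is the skew field of differential operators along the fibres of some rational map if and only if the core is a direct sum of algebras $\gt{sl}_{n_i}(F_i)$. The same condition decides whether the Poisson field $\C(\q^*)$ is that of a relative cotangent bundle. It follows that $\C(\q^*)$ is stably a Poisson--Weyl field exactly when this condition holds and $\C(\q^*)$ is stably rational over its invariants.

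As an application, we find all seaweed subalgebras of $\gt{sp}_{2n}$ that satisfy the original conjecture. The answer is read off from the central arcs of the meander graph.
\end{abstract}
\maketitle

\section{Introduction}

Let $\q$ be the Lie algebra of a connected linear algebraic group $Q$. Let $D(\q)$ be the skew field of fractions of its enveloping algebra, $P(\q)$ the Poisson field of rational functions on $\q^*$, and $I=P(\q)^Q$. A \emph{Weyl skew field} is the skew field of fractions of a Weyl algebra over $\C(z_1,\dots,z_r)$. Gelfand and Kirillov~\cite{GK} conjectured that $D(\q)$ is always of this kind, and Vergne~\cite{Ve} raised the analogous question for $P(\q)$. When the conjecture holds, $D(\q)$ is determined by $\dim\q$ and the index $\ind\q$. For the seaweed subalgebras of $\gt{gl}_n$ and $\gt{sp}_{2n}$, the index is computed by meander graphs~\cite{DK,PY}. One may ask whether these graphs also describe the skew field.

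The conjecture holds for $\gt{gl}_n$ and $\gt{sl}_n$~\cite{GK}, for solvable $\q$ (Borho, Joseph, McConnell; see~\cite{Pr} for the history), and in dimension at most eight~\cite{AOV2}. Alev, Ooms and Van den Bergh~\cite{AOV1} found semi-direct products for which it fails. Premet~\cite{Pr} disproved it for the simple Lie algebras of types other than ${\sf A}_n$, ${\sf C}_n$, ${\sf G}_2$. He used a modular version of the theorem of~\cite{CKPR} that $P(\q)$ is then not rational over $I$.

In this paper, we give a criterion that applies to \emph{every} algebraic Lie algebra. Two elementary operations lead from $\q$ to a semisimple Lie algebra $\s$ over a function field $F$, the \emph{core} of $\q$. We call $\s$ \emph{linear} if it is a direct sum of algebras $\gt{sl}_{n_i}(F_i)$, where the $F_i$ are finite extensions of $F$. Theorem~\ref{main} says that $D(\q)$ is a skew field of differential operators if and only if $P(\q)$ is the field of a relative cotangent bundle, and that both happen if and only if the core is linear. Corollary~\ref{stable} draws the consequences for the conjecture itself. The obstruction sees the arithmetic of $\s$ as well as its type, and it is independent of rationality. For instance, the conjecture fails for a $15$-dimensional parabolic subalgebra of $\gt{sp}_6$ whose core has type ${\sf A}_1$ and for which $P(\q)$ is rational over $I$. For the seaweeds in $\gt{sp}_{2n}$ we settle the conjecture completely (Theorem~\ref{sea}).

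The main point is that a torsor under a maximal torus, naturally attached to the core, cannot ramify along a divisor on which the Poisson bracket is regular (Proposition~\ref{unram}). Several tools are borrowed. The two operations are a form of the Mackey method, cf.~\cite{Du,Ng}, and they occur in Sadetov's work~\cite{Sa}. Reduction modulo $p$ was applied to the conjecture in~\cite{AOV1,Pr}. The Poisson bracket on the centre modulo $p$ is used as in~\cite{BK,KR,Ti}. For valuations as invariants of Poisson fields, see~\cite{GZ} and the references there.

All Lie algebras $\q$ are over $\C$.

\section{Generalities on algebroids and the core}

An \emph{algebroid} over a field $F\supset\C$ is a finite-dimensional $F$-vector space $\gt a\supset F$ with a $\C$-bilinear Lie bracket, such that $F$ is a commutative ideal and
\[
[a,fb]=f[a,b]+[a,f]b\qquad(a,b\in\gt a,\ f\in F).
\]
The algebra $U(\gt a)$ is generated by $F$ and $\gt a$, with relations $f\cdot a=fa$ and $ab-ba=[a,b]$. By the PBW theorem~\cite{Ri}, it has a filtration with associated graded algebra $S_F(\gt a/F)$. Hence it has a skew field of fractions $D(\gt a)$. Likewise, let $P(\gt a)$ be the field freely generated over $F$ by a basis of a complement of $F$ in $\gt a$, with the Poisson bracket extending that of $\gt a$.

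The algebroid $\C\oplus\q$ gives $D(\q)$ and $P(\q)$. If $B/B_0$ is a finitely generated field extension, then $B\oplus\Der_{B_0}B$ gives the \emph{skew field of differential operators} $D(B/B_0)$ and the \emph{cotangent field} $P(B/B_0)$. Thus $P(B/B_0)=B(y_1,\dots,y_N)$, where $y_i=\partial/\partial x_i$ for a transcendence basis $x_1,\dots,x_N$ of $B/B_0$. The Weyl skew fields and the Poisson--Weyl fields correspond to $B_0=\C(z)$, $B=\C(z,x)$.

The \emph{isotropy algebra} $\gt k=\{a\in\gt a\mid[a,F]=0\}$ is a Lie algebra over $F$. Its nilradical is an ideal of $\gt a$, because $\exp(T\ad a)$ is a semilinear automorphism of $\gt k\otimes_FF((T))$. Below, ideals are $F$-subspaces. The following operations preserve both $D(\gt a)$ and $P(\gt a)$.

{\bf I.} Let $\gt v$ be a commutative ideal of $\gt a$ with $F\subsetneq\gt v\subset\gt k$. Then $F'=D(\gt v)=P(\gt v)$ is the function field of the affine space $\gt v^*_1=\{\lambda\in\gt v^*\mid\lambda(1)=1\}$. Replace $\gt a$ by $\gt a'=F'\gt a$. This is the same algebroid over $F'$, whether it is formed in $D(\gt a)$ or in $P(\gt a)$. Here $\gt k'/F'$ is the stabiliser in $\gt k_{F'}$ of the generic point of $\gt v_1^*$, taken modulo $\gt v_{F'}$.

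{\bf II.} Let $\gt h\subset\gt k$ be an ideal of $\gt a$ which is a Heisenberg algebra with centre $F$. Choose standard generators $x_i,y_i$ of $\gt h$. For $a\in\gt a$, there is a unique $F$-combination $r(a)$ of symmetrised monomials of degrees $1$ and $2$ in $x_i,y_i$ such that $a-r(a)$ commutes with all $x_i,y_i$. The bracket of $a-r(a)$ and $b-r(b)$ is $[a,b]$ minus a polynomial of degree $\le2$, and it commutes with $x_i,y_i$. So these elements form an algebroid $\gt a_1$. For symmetrised polynomials of degree $\le 2$, commutators agree with Poisson brackets, so the same $\gt a_1$ arises in $P(\gt a)$. Replace $\gt a$ by the span of $\gt a_1$ and the $y_i$ over $F'=F(x)$. Here $\gt k'/F'\simeq(\gt k/\gt h)_{F'}$.

\begin{lm}
If neither operation applies, then $\gt k=F\oplus\s$, where $\s=[\gt k,\gt k]$ is semisimple or zero.
\end{lm}
\begin{proof}
Let $\gt n$ be the nilradical of $\gt k$. Its centre is $F$, since otherwise {\bf I} applies. If $\gt n$ has class $\ge3$, then {\bf I} applies to the sum of $F$ and the last but one non-zero term of the lower central series. If it has class $2$, then {\bf II} applies. So $\gt n=F$. As $[\gt k,\operatorname{rad}\gt k]\subset\gt n$ is central, the radical is nilpotent, and it equals $F$.
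\end{proof}

Both operations lower $\dim_F\gt a$. Starting from $\C\oplus\q$, we thus reach an algebroid with $\gt k=F\oplus\s$, where $F$ is rational over $\C$. We call the $F$-algebra $\s$ a \emph{core} of $\q$. It is linear if and only if it is quasi-split and each simple ideal is of inner type {\sf A} over its centroid. A purely transcendental extension of $F$ does not affect this property. Our main result is the following.

\begin{thm}\label{main}
For an algebraic Lie algebra $\q$ with a core $\s$, the following are equivalent:
\begin{itemize}
\item[\sf(i)] $D(\q)\simeq D(B/B_0)$ for some finitely generated fields $\C\subset B_0\subset B$;
\item[\sf(ii)] $P(\q)\simeq P(B/B_0)$ for some finitely generated fields $\C\subset B_0\subset B$;
\item[\sf(iii)] $\s$ is linear.
\end{itemize}
In this case one can take $B_0=I$ and the same field $B$, rational over $\C$, in {\sf(i)} and {\sf(ii)}.
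\end{thm}

In particular, linearity does not depend on the choices made in constructing $\s$.

\begin{ex}\label{siegel}
Let $\p_b=\gt{gl}_b\ltimes S^2\C^b$, a maximal parabolic subalgebra of $\gt{sp}_{2b}$. Apply {\bf I} to $\C\oplus S^2\C^b$. Then $F$ is generated by the entries of a generic symmetric matrix $S$, and $\gt k=F\oplus\gt{so}(S)$. For $b\ge3$ the core is $\gt{so}(S)$. It is not linear, since $S$ is anisotropic.

For $b=3$, write an element of $\gt{so}(S)$ as a vector $w$. Then $c=S(w,w)/\det S$ is an invariant, and this equation can be solved rationally for $S_{11}$. Hence $I=\C(c)$ and $P(\p_3)$ is rational over $I$.
\end{ex}

We record two properties of the core. Let $X\in\s\otimes_FP(\q)$ be the tautological element, defined by $(X,\zeta)=\zeta$ for $\zeta\in\s$, where $(\ ,\ )$ is the Killing form.

\begin{lm}\label{cas}
The field $P(\q)$ is purely transcendental over $F(\s^*)$, and $I\subset F(\s^*)^{\s}$. The characteristic polynomial of $\ad X$ has coefficients in $I$.
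\end{lm}
\begin{proof}
The first claim is clear. Since $\gt a/\gt k$ acts faithfully on $F$, the Poisson commutant of $F$ is $F(\s^*)$. This gives the second claim. Over a finite extension of $F$ splitting $\s$, an element of $\gt a$ acts on $\s$ as the sum of an inner derivation and a derivation killing a Chevalley basis. Both kill the coefficients in question.
\end{proof}

\begin{lm}\label{unir}
The core splits over a field $\Omega\supset F$ which is rational over $\C$. In particular, the centroids of its simple ideals are unirational over $\C$.
\end{lm}
\begin{proof}
We show that, at each stage, a Levi factor of $\gt k_\Omega$ is of the form $\gt l\otimes_\C\Omega$ for some rational $\Omega\supset F$. This is clear initially and is preserved by {\bf II}. Consider {\bf I}. Let $H$ be the $\Omega$-group of automorphisms of $\gt k_\Omega$ generated by the exponentials of the nilradical and of the root spaces of $\gt l$. It is dominated by an affine space $\mathbb A$ over $\Omega$.

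By Malcev's theorem, each semisimple subalgebra of $\gt k_{\overline\Omega}$ is $H$-conjugate to $\gt r_{\overline\Omega}$ for one of finitely many complex subalgebras $\gt r\subset\gt l$. Hence $H\cdot(\gt v_1^*)^{\gt r}$ is dense in $\gt v^*_1$ for some $\gt r$ whose dimension is that of a Levi factor of the stabiliser of the generic point. The function field of the affine space $\mathbb A\times(\gt v_1^*)^{\gt r}$ over $\Omega$ then contains $F'$. Over it, a conjugate of $\gt r$ is a Levi factor of that stabiliser.
\end{proof}

\section{Lie algebras with a linear core}

In this section, we prove that {\sf(iii)} implies {\sf(i)} and {\sf(ii)}, in the precise form stated in Theorem~\ref{main}.

{\bf 1.} \emph{Removing the core.} Let $\s=\bigoplus\gt{sl}_{n_i}(F_i)$. An element of $\gt a$ acts on $\s$ as the sum of an inner derivation and the entrywise action of a derivation of the fields $F_i$. Hence $\gt a=\gt a_0\oplus\s$, where $\gt a_0$ is the subalgebroid centralising all $\gt{sl}_{n_i}(\C)$.

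By~\cite{GK}, we have $D(\gt{sl}_n)\simeq D(\C\oplus V_n)$, where $V_n$ is spanned by $\binom n2$ Weyl pairs and $n-1$ central elements. The proof rests on the linearity of the Casimir elements in the entries of one row, and it also gives $P(\gt{sl}_n)\simeq P(\C\oplus V_n)$. Put $\gt b=\gt a_0\oplus\bigoplus(F_i\otimes_\C V_{n_i})$. Here $\gt a_0$ acts on the fields $F_i$, and $[f\otimes u,f'\otimes u']=\operatorname{Tr}_{F_i/F}(ff')[u,u']$ within each summand.

Let $\tilde F/F$ be a finite Galois extension containing all $F_i$. Then $U(\tilde F\otimes\gt a)$ is the tensor product over $\C$ of $U(\tilde F\otimes\gt a_0)$ and of one copy of $U(\gt{sl}_{n_i})$ for each $F$-embedding of $F_i$ in $\tilde F$. The Galois group permutes these copies. Using the same isomorphism on all copies, we get an equivariant isomorphism $D(\tilde F\otimes\gt a)\simeq D(\tilde F\otimes\gt b)$. Taking invariants gives $D(\gt a)\simeq D(\gt b)$, and likewise $P(\gt a)\simeq P(\gt b)$. The isotropy algebra of $\gt b$ is nilpotent. Applying {\bf I} and {\bf II} to $\gt b$, we may therefore assume that $\gt k=F$.

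{\bf 2.} \emph{Removing the twist.} Now $\gt a/F\subset\Der F$, and $I$ is its field of constants. If $N=\dim\gt a/F$, then the bracket of $P(\q)$ has rank $2N$. By Rosenlicht's theorem, this rank equals $\trdeg_IP(\q)=\trdeg_IF+N$. Hence $\gt a/F=\Der_IF$. Choose a transcendence basis $x_i$ of $F/I$ and lifts $y_i\in\gt a$ of $\partial/\partial x_i$. Put $\beta=\sum_{i<j}[y_i,y_j]\,dx_i\wedge dx_j$. Up to signs, the symplectic form of $P(\q)/I$ is $\omega=\sum dy_i\wedge dx_i+\beta$.

The form $\omega$ is exact. Indeed, over a finite extension of $I$, the generic fibre of the rational quotient of $\q^*$ is birational to an orbit $Q\cdot f$. The pull-back of $\omega$ to $Q$ is $\pm d\langle f,g^{-1}dg\rangle$. Restrict this equality to a subvariety of $Q$ that is generically finite over the orbit, and take the trace.

Giving the $y_i$ general constant values, we see that $\beta=d\sum\gamma_i\,dx_i$ with $\gamma_i\in F$. The elements $y_i-\gamma_i$ commute. Thus $\gt a\simeq F\oplus\Der_IF$, and we take $B=F$. \qed

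\section{Poisson valuations and cotangent fields}\label{val}

Let $K\supset\C$ be a field, and $L$ a finitely generated extension of $K$ in which $K$ is algebraically closed. Let $L$ carry a $K$-bilinear Poisson bracket, with bivector $\pi$. In this section we are given a field $K\subset F\subset L$, a semisimple Lie algebra $\s\ne0$ over $F$, and an $F$-linear Lie homomorphism $\s\to L$. We assume that $F$ commutes with $F$ and with the image of $\s$. Define $X\in\s_L$ by requiring that $(X,\zeta)$ be the image of $\zeta\in\s$. We also assume that $X$ is regular semisimple, and that the values $\alpha(X)$ of the roots $\alpha\in\Phi$ are distinct and algebraic over $K$.

{\bf I.} \emph{Models.} Let $\tilde K$ and $\tilde L$ be obtained by adjoining the $\alpha(X)$, and let $\cG$ be their Galois group. It acts on $\Phi$ and on the coweight lattice $\Lambda$. Let $R\supset\tilde K$ be a subring of a field $E\supset\tilde L$. An \emph{$R$-model} is the $R$-span of a Chevalley basis of $\s_E$ adapted to the centraliser of $X$. Each model contains $X$. The models form a torsor under $\Lambda\otimes(E^\times/R^\times)$.

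Let $v$ be a discrete valuation of $L/K$, with ring $\cO_v$. Choose an extension $\tilde v$ to $\tilde L$, with decomposition group $\cG_v$. The $\cO_{\tilde v}$-models form a $\Lambda$-torsor $\cA_v$, on which $\cG_v$ acts by affine maps. We say that $v$ is \emph{unramified} if $\cG_v$ has a fixed point in $\cA_v$. This notion does not involve the bracket. An extension of an unramified valuation to a larger field is unramified. The converse holds if the ramification index is $1$ and the residue extension is regular, since then $\cA_v$ and $\cG_v$ do not change.

For a point $y$ of the rational affine space $\cA_{v,\Q}$, the class of $\alpha(y)$ modulo $\Z$ is well defined.

\begin{lm}\label{fix}
If $v$ is ramified, then there are a $\cG_v$-fixed point $y\in\cA_{v,\Q}$ and a root $\alpha$ such that $\alpha(y)\notin\Z$ and $\sum_{\gamma\in\cG_v}\gamma\alpha=0$.
\end{lm}
\begin{proof}
Let $y$ be the barycentre of an orbit. Let $\Phi_0$ be the set of roots vanishing on $\Lambda^{\cG_v}$, that is, the roots with orbit sum zero. Choose simple roots so that a general element of $\Lambda^{\cG_v}$ is dominant. Up to the Weyl group of $\Phi_0$, each element of $\cG_v$ preserves the simple roots. So $\cG_v$ permutes the fundamental coweights orthogonal to $\Phi_0$, which form a basis of $\Lambda_0=\Lambda\cap\Phi_0^\perp$. Thus $H^1(\cG_v,\Lambda_0)=0$. If $\alpha(y)\in\Z$ for all $\alpha\in\Phi_0$, then $\cA_v\cap(y+\Q\Lambda_0)$ is a non-empty $\cG_v$-stable $\Lambda_0$-torsor. It then has a fixed point, a contradiction.
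\end{proof}

{\bf II.} \emph{The polar part of a model.} Let $v$ be divisorial, with uniformiser $t$, and let $dt,du_2,\dots,du_n$ be a basis of $\Omega_{\cO_v/K}$. Fix a $\cG_v$-fixed point $y\in\cA_{v,\Q}$, with denominator $e$. Put $E=\tilde L(s)$, where $s^e=t$, and $R=\cO_{\tilde v}[s]$. The point $y$ defines an $R$-model $M$, stable under $\Sigma=\cG_v\times\mu_e$.

The group $\mu_e$ gives a $\Z/e$-grading of $\bar M=M/sM$. The centraliser $\bar{\gt t}$ of $\bar X$ has degree $0$, and the root space of $\alpha$ has degree $0$ if and only if $\alpha(y)\in\Z$. The forms $df/f$, $f\in E^\times$, span the lattice
\[
\cL=R\,ds/s\oplus R\,du_2\oplus\dots\oplus R\,du_n .
\]
For $\xi=\sum\xi^i\zeta_i\in\s_E$ with $\zeta_i\in\s$, put $\kappa_\xi=\sum\xi^i\,d(X,\zeta_i)$. This form is well defined modulo $E\,dF$. For any representatives,
\begin{equation}\label{br}
\pi(\kappa_\xi,\kappa_\eta)=(X,[\xi,\eta]),\qquad\pi(\kappa_\xi,dF)=0 .
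\end{equation}

Let $\delta$ be an $F$-linear derivation of $E$ which is \emph{logarithmic}, i.e., $\delta(\cL)\subset R$. It acts on $\s_E=\s\otimes_FE$. There is $\theta_\delta\in\s_E$ such that $\delta-\ad\theta_\delta$ kills a given adapted Chevalley basis of $M$. Then $\delta X=[\theta_\delta,X]$. Modulo $M$, the element $\theta_\delta$ is characterised by the property that $\delta-\ad\theta_\delta$ preserves $M$.

Let $M^+$ be one of the following $\Sigma$-stable modules:
\begin{itemize}
\item[(a)] $M+\sum_\delta R\,\theta_\delta$;
\item[(b)] $M+\gt n_E$, where $\gt n$ is the nilradical of a Borel subalgebra of $\s$ defined over $F$.
\end{itemize}
Put $M^-=\{m\in M\mid(m,M^+)\subset R\}$, and let $N\subset\bar M$ be the image of $M\cap sM^+$. The space $N$ is $\Sigma$-stable. The image of $M^-$ in $\bar M$ is $N^\perp$, as one sees in a basis of $M$ adapted to $M^+$.

\begin{lm}\label{polar}
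{\sf(i)} Over an extension of the residue field, $N$ lies in the nilradical of a Borel subalgebra of $\bar M$.

{\sf(ii)} Let $\bar\xi\in\bar{\gt t}^\perp$ have degree $j$, $0\le j<e$, and let $[\bar X,\bar\xi]\in N^\perp$. Then $\bar\xi$ lifts to $\xi\in M$ such that $[X,\xi]\in M^-$ and $\kappa_\xi$ has a representative in $s^j\cL$.
\end{lm}
\begin{proof}
(i) Let $F'/F$ be a finite extension splitting $\s$, and $\gt n$ the nilradical of any Borel subalgebra of $\s_{F'}$. Extend the valuation to $E'=EF'$, with ring $R'$. The derivations $\delta$ remain logarithmic, since the residue characteristic is zero. By the Iwasawa decomposition, $M_{R'}=\Ad(nh)M_0$. Here $M_0$ is the $R'$-span of a Chevalley basis of $\s_{F'}$ adapted to $\gt n$, the element $n$ lies in $\exp\gt n_{E'}$, and $h$ lies in the corresponding torus. Therefore, modulo $M_{R'}$,
\[
\theta_\delta\equiv\delta(n)n^{-1}+\Ad(nh)(h^{-1}\delta h)\in\gt n_{E'}+M_{R'} .
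\]
So in both cases $M^+$ contains all $\theta_\delta$ and lies in some $\gt n_{E'}+M_{R'}$. Hence $N$ lies in the reduction of $\gt n_{E'}\cap M_{R'}$, which is the nilradical of a Borel subalgebra.

(ii) By (i), $N\cap\bar{\gt t}=0$. So $M^-$ projects onto the centraliser $\gt t_M$ of $X$ in $M$, along $[X,M]$. Lift $[\bar X,\bar\xi]$ to a $\mu_e$-eigenvector $m\in M^-$. Its projection lies in $s\gt t_M$. After subtracting an eigenvector in $sM^-$, we may assume that $m=[X,\xi]$, with $\xi$ an eigenvector lifting $\bar\xi$.

Then $\kappa_\xi(\delta)=(\delta X,\xi)=(\theta_\delta,m)\in R$ for all $\delta$. This means that $\kappa_\xi\in\cL+E\,dF$. Averaging, we get a representative in $\cL$ which is an eigenvector of degree $j$. It lies in $s^j\cL$, because $\cL$ has a $\mu_e$-invariant basis.
\end{proof}

{\bf III.} \emph{The obstruction.} We call $v$ a \emph{Poisson valuation} if $\{\cO_v,\cO_v\}\subset\cO_v$.

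\begin{prop}\label{unram}
Every divisorial Poisson valuation of $L/K$ is unramified.
\end{prop}
\begin{proof}
Suppose that $v$ is ramified, and take $y,\alpha$ from Lemma~\ref{fix}. Let $M^+$ be as in (a) or (b). Let $\bar M'$ be the sum of the components of non-zero degree, and $N'=N\cap\bar M'$. The operator $A=\ad\bar X$ is invertible on $\bar M'$. In the next paragraph, orthogonal complements are taken in $\bar M'$.

We claim that the form $(\bar X,[\bar\xi,\bar\eta])=(A\bar\xi,\bar\eta)$ is non-zero on $A^{-1}(N'^\perp)=(AN')^\perp$. Otherwise $N'^\perp\subset AN'$. Since $N'$ is isotropic by Lemma~\ref{polar}(i), we get $N'=N'^\perp=AN'$. So $N'$ is a sum of root spaces, and it contains the root space of $\alpha$ or of $-\alpha$. It then contains those of the whole $\cG_v$-orbit of this root. But $N'$ generates a $\bar{\gt t}$-stable subalgebra of nilpotent elements. Hence its roots lie in a positive system and cannot add up to zero. This proves the claim.

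Lemma~\ref{polar}(ii) and \eqref{br} now give $\xi,\eta$ and $0<j<e$ such that $[X,\xi],[X,\eta]\in M^-$ and
\[
\kappa_\xi=s^j\kappa',\qquad\kappa_\eta=s^{e-j}\kappa'',\qquad\kappa',\kappa''\in\cL,\qquad t\,\pi(\kappa',\kappa'')\in R^\times .
\]
As $v$ is Poisson, $t\pi$ is $R$-valued on $\cL$, and modulo $s$ it vanishes on the span of the $du_i$. Thus its reduction has rank $2$, and its kernel lies in that span. This kernel is the orthogonal complement of $\kappa',\kappa''$. Modulo $s$, the coefficient of $ds/s$ in $df/f$ is the valuation of $f$. Consequently,
\begin{equation}\label{unit}
f\in E^\times,\quad\pi(\kappa_\xi,df)=\pi(\kappa_\eta,df)=0\quad\Longrightarrow\quad f\in R^\times .
\end{equation}
Applying this in case (a), we see from \eqref{br} that $v$ is trivial on $F$.

Let $F''$ be the function field of the variety of Borel subalgebras of $\s$, and $L''$ the field of fractions of $L\otimes_FF''$. Extend the bracket to $L''$ by declaring a transcendence basis $w$ of $F''/F$ central. Extend $v$ to $L(w)$ as the Gauss valuation. It is trivial on $F(w)$, so it extends to $L''$ with an \'etale extension of valuation rings. The new valuation is divisorial and Poisson. It is still ramified, since the residue extension is regular. Hence we may assume that $\s$ is quasi-split over $F$.

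Now use case (b). Then $[X,\xi]$ and $[X,\eta]$ are orthogonal to $\gt n$. By \eqref{br} and \eqref{unit}, $(X,\zeta)\in\cO_v$ for all $\zeta\in\gt n$. The nilradicals of the Borel subalgebras span $\s$, so $X\in\s\otimes_F\cO_v$. The lattice $\s\otimes_F\cO_{\tilde v}$ has semisimple reduction and is the sum of the eigenspaces of $\ad X$ in it. It is therefore a model, and it is $\cG_v$-stable. This is a contradiction.
\end{proof}

\begin{prop}\label{cot}
If $L=P(K_1/K)$ is a cotangent field, then $\s_L$ is quasi-split and \emph{all} divisorial valuations of $L/K$ are unramified.
\end{prop}
\begin{proof}
The ring $K_1[y_1,\dots,y_N]$ is closed under the bracket, so its prime divisors are unramified. Put $\tilde K_1=K_1\tilde K$. Since $\tilde K_1[y]$ is factorial, a $\tilde K_1$-model is the same as a family of local models at its primes that agree almost everywhere with those of a fixed basis. The latter models are permuted by $\cG$ at almost all primes. Over each remaining prime, choose a $\cG_v$-fixed model and its $\cG$-translates. This yields a $\cG$-stable $\tilde K_1$-model. Thus $\s_L=\s_1\otimes_{K_1}L$ for a Lie algebra $\s_1$ over $K_1$ containing $X$.

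Consider $v=-\deg_y$, with $e=1$ and $M=\s_1\otimes R$. The bracket lowers the degree, so $\pi(\cL,\cL)\subset tR$. Take $M^+$ as in (a). By Lemma~\ref{polar}(ii) and \eqref{br}, the space $\{\bar\xi\in\bar{\gt t}^\perp\mid[\bar X,\bar\xi]\in N^\perp\}$ is isotropic for the symplectic form $(\bar X,[\ ,\ ])$ on $\bar{\gt t}^\perp$. Its dimension is $\#\Phi-\dim N$. So $\dim N\ge\#\Phi/2$, and $N$ is the nilradical of a $\cG$-stable Borel subalgebra. Hence $\s_1$ is quasi-split over the residue field of $v$. This field is rational over $K_1$, so $\s_1$ is quasi-split.

Finally, let $w$ be any divisorial valuation of $L/K$. If it is trivial on $K_1$, then $\s_1$ gives a stable model. Otherwise its restriction $w_1$ to $K_1$ is divisorial. Choose $x_i'$ such that the $dx_i'$ form a basis of $\Omega_{\cO_{w_1}/K}$, and put $y_i'=\partial/\partial x_i'$. The Gauss extension of $w_1$ to $L=K_1(y')$ is a Poisson valuation, hence unramified. So $w_1$ is unramified for $(\s_1,X)$, and therefore $w$ is unramified.
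\end{proof}

\section{Reduction modulo primes and the end of the proof}

We first pass from skew fields to Poisson fields.

\begin{prop}\label{modp}
Suppose that {\sf(i)} or {\sf(ii)} of Theorem~\ref{main} holds. Then $L_0=P(\q)$ is a Poisson subfield of a cotangent field $L=P(K_1/K)$, where $\C\subset K$ and $K$ is algebraically closed in $K_1$, such that:
\begin{itemize}
\item[\sf(1)] $L=K\cdot L_0$, and $L_0$ is algebraically closed in $L$;
\item[\sf(2)] if $E/L_0$ is finite and $E$ is unirational over $\C$, then $\operatorname{Br}(E)\to\operatorname{Br}(EL)$ is injective.
\end{itemize}
\end{prop}
\begin{proof}
In case {\sf(ii)}, take $L=L_0$. Assume {\sf(i)}. Choose transcendence bases $z_1,\dots,z_r$ of $B_0/\C$ and $x_1,\dots,x_N$ of $B/B_0$. Write $B=\C(z,x)(b)$, where $b$ has a monic minimal polynomial $m\in\C[z,x][T]$, of degree $\mu$. Let $W$ be the algebra generated by $z,x,b,m'(b)^{-1}$ and $y_i=\partial/\partial x_i$. We identify its skew field of fractions with that of $U=U(\q)$. Choose a basis $\xi_i$ of $\q$ consisting of differentials of homomorphisms $\mathbb G_a\to Q$ and $\mathbb G_m\to Q$. Put $\varepsilon_i=0$ or $1$ accordingly.

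{\bf 1.} \emph{Reduction.} Write the generators of each of $U,W$ as fractions in the other algebra, and then write the denominators as fractions in the first one. All these data are defined over a finitely generated field $k_0$. By Cassels' theorem~\cite{Ca}, $k_0$ embeds in $\Q_p$ for infinitely many $p$, with any given finite set of non-zero elements going to units. So we can fix a sequence of primes and embeddings such that each element of $k_0^\times$ is a unit for all but finitely many $p$. Fix a non-principal ultrafilter on this sequence. Statements about $p$ are meant for almost all $p$, and $\prod$ denotes the ultraproduct.

Extend scalars to the maximal unramified extension of $\Q_p$. The reductions $U_p$ and $W_p$ are domains. They are finite over central affine subalgebras of dimensions $\dim\q$ and $2N+r$. The $p$-adic valuation of $U$ extends to the skew field, with residue skew field $\Delta=\operatorname{Frac}U_p$. The generators of $W$ are integral for it, and our denominators are units. We get a homomorphism $W_p\to\Delta$ whose image generates $\Delta$. Hence $\dim\q\le2N+r$, and equality forces injectivity. The opposite inequality follows by exchanging $U$ and $W$. So $\Delta=\operatorname{Frac}W_p$.

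Put $K_p=\Fp(z)$, $\hat x_i=x_i^p$, $\hat y_i=y_i^p$ and $\hat b=b^p$. The centre of $\Delta$ is $Z_p=K_p(\hat x,\hat b,\hat y)$, and $[\Delta:Z_p]=p^{2N}$. It has the Poisson bracket $\{f,g\}=-p^{-1}[\tilde f,\tilde g]\bmod p$, where $\tilde f,\tilde g$ are lifts. The field $K_p$ is central, and $\hat x_i,\hat y_i$ are canonical coordinates~\cite{BK}. The elements $c_i=\xi_i^p-\varepsilon_i\xi_i\in Z_p$ are algebraically independent and satisfy the commutation relations of the $\xi_i$~\cite{KR}. By the PBW theorem,
\begin{equation}\label{ppower}
[Z_p:\Fp(c)]\ \text{ divides }\ p^{\dim\q}.
\end{equation}

{\bf 2.} \emph{A degree bound.} Fix $i$, drop it from the notation, and write $\xi=w_1^{-1}w_2$ with $w_1,w_2\in W$. The monomials $b^jx^\alpha y^\gamma$ with $j<\mu$ and $\alpha_l,\gamma_l<p$ form a basis of $\Delta$ over $K_p(\hat x,\hat y)$. Multiply $w_1,w_2$ on the left by a fixed large power of the discriminant of $m$. Then they take each basis monomial to a $K_p$-combination of monomials $b^{j'}x^{\alpha'}y^{\gamma'}$ with $j'<\mu$ and $|\alpha'|+|\gamma'|\le|\alpha|+|\gamma|+d$. Here $d$ does not depend on $p$.

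Let $\Nm$ be the determinant of left multiplication over $K_p(\hat x,\hat y)$. Expanding it, we see that $\Nm(Tw_1-w_2)\in K_p[\hat x,\hat y,T]$ has degree at most $d\mu p^{2N-1}$ in $\hat x,\hat y$. Let $\chi$ be the characteristic polynomial of $c$ in the extension $Z_p/K_p(\hat x,\hat y)$. Since $T^p-\varepsilon T-c=\prod_{j\in\mathbb F_p}(T-\varepsilon j-\xi)$, we have
\[
\Nm(w_1)^p\,\chi(T^p-\varepsilon T)^{p^{2N}}=\prod_{j\in\mathbb F_p}\Nm\bigl((T-\varepsilon j)w_1-w_2\bigr).
\]
By Gauss' lemma, the primitive multiple of $\chi$ in $K_p[\hat x,\hat y][T]$ has degree at most $d\mu$ in $\hat x,\hat y$.

{\bf 3.} \emph{The limit.} The field $\prod\Fp$ is algebraically closed, has the cardinality of $\C$, and contains $k_0$. We identify it with $\C$ over $k_0$. Put $K=\prod K_p$, $K_1=K(\hat x,\hat b)$ and $L=K_1(\hat y)\subset\prod Z_p$. Then $L=P(K_1/K)$.

For any fields $k_p$ with $k=\prod k_p$ of characteristic zero, and finitely many variables $u$, the field $k(u)$ is algebraically closed in $\prod k_p(u)$. Indeed, a rational root of a polynomial of bounded degree has bounded degree. The extension is thus regular. So the assertion persists when finitely many elements algebraic over $k(u)$ are adjoined to both fields.

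Hence $L$ is algebraically closed in $\prod Z_p$. By Step 2, $c_i\in L$, and $L_0=\C(c)$ is a Poisson subfield of $L$ isomorphic to $P(\q)$. Some $2N$ of the $c_i$ are algebraically independent over $K_p$ for almost all $p$. So $L$ is algebraic over $K(c)$. By the previous paragraph, $K(c)$ is algebraically closed in $\prod K_p(c)$, and $L_0$ is algebraically closed in $\prod\Fp(c)$. Therefore the degree of any $f=(f_p)\in L$ over $K(c)$ equals that of $f_p$ over $K_p(c)$. By \eqref{ppower}, this degree is $1$. The same argument applies to $f$ algebraic over $L_0$. This proves {\sf(1)}, which is unaffected when we replace $K$ by its algebraic closure in $K_1$.

{\bf 4.} \emph{Brauer groups.} Let $A\in\operatorname{Br}(E)$ have order $\ell^n>1$, with $\ell$ prime. Choose a smooth projective model $Y$ of $E$ such that $A$ is regular on the complement $Y^\circ$ of a simple normal crossings divisor. Spread these data out, and let $Y_p,Y_p^\circ,A_p$ be their reductions. Smooth and proper base change gives $H^2(Y^\circ,\mu_{\ell^n})\simeq H^2(Y_p^\circ,\mu_{\ell^n})$.

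As $Y$ is unirational, $H^2(Y,\cO)=0$. So $H^2(Y,\Z_\ell(1))$ is spanned by divisor classes. It follows that $\operatorname{Pic}(Y)/\ell^n\to\operatorname{Pic}(Y_p)/\ell^n$ is onto, and then the same holds for $Y^\circ$. The Kummer sequence now shows that $A_p\ne0$ in $\operatorname{Br}(Y_p^\circ)\subset\operatorname{Br}(\Fp(Y_p))$. If $EL$ split $A$, then by \eqref{ppower} an extension of $p$-power degree would split $A_p$. This is impossible for $p\ne\ell$.
\end{proof}

\begin{proof}[End of the proof of Theorem~\ref{main}]
Assume {\sf(i)} or {\sf(ii)}, let $\s\ne0$, and take $L$ from Proposition~\ref{modp}. By {\sf(1)}, $I$ lies in the Poisson centre $K$ of $L$, and $I$ is algebraically closed in $K$. Both $\trdeg_KL$ and $\trdeg_IL_0$ equal the rank of the bracket. Hence $K$ and $L_0$ are linearly disjoint over $I$. By Lemma~\ref{cas}, Proposition~\ref{cot} applies to $\s\otimes_FFK$ and $X$.

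Suppose that a simple ideal of $\s$ is not of inner type {\sf A} over its centroid $F_1$. Let $F'$ be the function field of the variety of Borel subalgebras of $\s_{F_1}$. Then $\s_{F'}$ is quasi-split and has an absolutely simple ideal $\s'$ which is not of inner type {\sf A}. Let $G$ be the adjoint group of $\s_{F'}$, let $\beta$ be the highest root of $\s'$, and put $\tau=\beta^\vee(-1)$. The cocharacter $\beta^\vee$ is defined over $F'$, and $\tau\ne1$. The algebra $\s'^\tau$ is semisimple unless $\s'$ is of outer type {\sf A}. In that case its centre is the Lie algebra of a non-split one-dimensional torus.

Let $(g,X_0)$ be the generic point of $G\times\s_{F'}^\tau$, and $u$ a new variable. The weights of $\beta^\vee$ on $\s_{F'}^\tau$ are even, so
\[
X(u)=\Ad\bigl(g\,\beta^\vee(\sqrt u)\bigr)X_0
\]
is defined over $F'(G\times\s^\tau_{F'})(u)$. It is a generic element of $\s$. So $X\mapsto X(u)$ embeds $L_0$ in a purely transcendental extension of this field. Consider the $u$-adic valuation of that extension. It is trivial on $I$ by Lemma~\ref{cas}.

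The image of $\s\otimes R$ under $\Ad(g\beta^\vee(\sqrt u))$, where $R$ is the valuation ring containing $\sqrt u$, is a stable model. It gives a fixed point $y$ such that $\alpha(y)\in\Z$ if and only if $\alpha(\tau)=1$. The decomposition group contains the Weyl group of $\s'^\tau$, and it fixes no non-zero central cocharacter of $\s'^\tau$. So it fixes no non-zero coweight of $\s'$. Hence all fixed points agree with $y$ on the roots of $\s'$, and none of them is integral. The $u$-adic valuation is therefore ramified.

Its restriction to $L_0$ is then a ramified divisorial valuation of $L_0/I$. As $K/I$ is regular, this restriction extends to a divisorial valuation of $L/K$ with ramification index $1$ and regular residue extension. The extension is ramified, contrary to Proposition~\ref{cot}.

Thus $\s=\bigoplus\gt{sl}_1(A_i)$, where $A_i$ is a central simple algebra over a finite extension $F_i$ of $F$. Since $\s_L$ is quasi-split, $A_i$ splits over $F_iL$. The field $F_iL_0$ is purely transcendental over $F_i$, and it is unirational by Lemma~\ref{unir}. By {\sf(2)}, $A_i$ splits over $F_iL_0$, and hence over $F_i$. So $\s$ is linear.
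\end{proof}

\section{Applications to the Gelfand--Kirillov conjecture and to seaweeds}

The algebra $\p_1$ is two-dimensional, and $D(\p_1)$ is the first Weyl skew field. We say that $D(\q)$ is \emph{stably Weyl} if $D(\q\oplus\p_1^m\oplus\C^r)$ is a Weyl skew field for some $m,r$. We use the same term for $P(\q)$. The operations {\bf I} and {\bf II} can be applied to one direct summand at a time. So the core of a direct sum is linear if and only if the cores of the summands are.

\begin{cor}\label{stable}
{\sf(i)} If $D(\q)$ is stably Weyl, then the core of $\q$ is linear.

{\sf(ii)} $P(\q)$ is stably Weyl if and only if the core is linear and $P(\q)$ is stably rational over $I$. In this case $D(\q)$ is stably Weyl, too.
\end{cor}
\begin{proof}
Theorem~\ref{main} gives (i) and the necessity of linearity in (ii). Stable rationality is clearly necessary. Conversely, assume both conditions and take $B$ from the theorem. Since $P(\q)=B(y)$, we have $B(t_1,\dots,t_m)=I(x_1,\dots,x_l)$ for suitable variables. Then $D(\q\oplus\p_1^m)=D(I(x)/I)$. Moreover, $I(x)$ is rational over $\C$, because $B$ is. So adding $l$ central variables gives a Weyl skew field. The same argument applies to $P(\q)$.
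\end{proof}

We turn to seaweeds, in the notation of~\cite{PY}. Let $\un a=(a_1,\dots,a_s)$ and $\un b=(b_1,\dots,b_t)$ be compositions with sums at most $n$. The seaweed $\q_n(\un a\mid\un b)\subset\gt{sp}_{2n}$ is the stabiliser of a standard isotropic flag with steps $\un a$ and of an opposite one with steps $\un b$.

Its meander graph $\Gamma$ has $2n$ vertices on a horizontal line. Cut them into blocks of sizes $a_1,\dots,a_s,2(n-\sum a_i),a_s,\dots,a_1$. In each block, join the vertices symmetric about its middle by arcs above the line. Do the same with $\un b$ below the line. The arcs of the two middle blocks are \emph{central}. A \emph{central circle} is a cycle formed by two central arcs. Two central arcs on the same side are \emph{adjacent} if no central arc lies between them.

\begin{thm}\label{sea}
For $\q=\q_n(\un a\mid\un b)$, the following are equivalent:
\begin{itemize}
\item[\sf(i)] $D(\q)$ is a Weyl skew field;
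\item[\sf(ii)] the core of $\q$ is linear;
\item[\sf(iii)] $\Gamma$ has at most one central circle, and any two central arcs that lie on the same side and in the same connected component are adjacent.
\end{itemize}
\end{thm}
\begin{proof}
Write $\q\leadsto\q'$ if $D(\q)\simeq D(\q'\oplus\p_1^m)$ for some $m$. We follow the inductive procedure of~\cite{Pa}, which was devised for the index, and check that it works for skew fields.

Suppose that a group $H$ acts linearly on $V$, the orbit $H\cdot f$ is dense in $V^*$, and $H\to H\cdot f$ has a rational section. Then $\gt h\ltimes V\leadsto\gt h_f$. Indeed, operation {\bf I} gives $F=\C(V^*)$ and $\gt a=F\oplus(F\otimes\gt h)$. Here $F\otimes\gt h$ is the Atiyah algebroid of $H\to H\cdot f$. The section identifies it with $\Der F\oplus(F\otimes\gt h_f)$.

{\bf 1.} Let both compositions be non-empty. We may assume that $c=b_1-a_1\ge0$. Omitting zero parts, we have
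\[
\q=(\gt{gl}(A)\oplus\q')\ltimes\Hom(A,C),\qquad\q'=\q_{n-a_1}(a_2,\dots\mid c,b_2,\dots).
\]
Here $\dim A=a_1$, and $C$ is the $c$-dimensional member of the second flag of $\q'$. If $c=0$, we split off $\gt{gl}_{a_1}$. In $\Gamma$, this removes components without central arcs. Otherwise let $f\in\Hom(C,A)$ be generic.

If $a_1\le c$, then $f$ is onto. Its stabiliser is isomorphic to the stabiliser of $\ker f$ in $\q'$. A section is given by $GL(A)$ and a unipotent subgroup of $GL(C)$ that acts simply transitively on the big cell of the Grassmannian. So
\[
\q\leadsto\q_{n-a_1}(a_2,\dots\mid c-a_1,a_1,b_2,\dots).
\]
In $\Gamma$, the paths through the vertices $1,\dots,a_1$ are shortened and these vertices are deleted.

If $a_1>c$, then $f$ is injective, and $GL(A)$ provides a section. The stabiliser is $(\gt{gl}(A/C)\oplus\q')\ltimes\Hom(A/C,C)$. So
\[
\q\leadsto\q_{n-c}(a_1-c,a_2,\dots\mid a_1,b_2,\dots).
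\]
In $\Gamma$, the lower arcs at $1,\dots,c$ are contracted, and the vertices $c+1,\dots,a_1$ are given a half-turn.

In each case the mirror image of the move is made on the right, cf.~\cite[Section 3]{PY}. The moves preserve the central arcs, their order, and their distribution among the components. So they preserve {\sf(iii)}.

{\bf 2.} We arrive at a parabolic subalgebra, say $\p=\q_n(\varnothing\mid\un b)$. Put $d=n-\sum b_j$. Then
\[
\p=(\gt{gl}_{b_1}\oplus\p')\ltimes\bigl((\C^{b_1}\otimes V')\oplus S^2\C^{b_1}\bigr),\qquad\p'=\q_{n-b_1}(\varnothing\mid b_2,\dots)\subset\gt{sp}(V').
\]
Let $S$ be the symmetric matrix of generators of $S^2\C^{b_1}$, and split $V'=V_+\oplus V_-$ into Lagrangian subspaces. The generators of $\C^{b_1}\otimes V_+$, together with those of $\C^{b_1}\otimes V_-$ multiplied by $S^{-1}$, form Weyl pairs commuting with $S$.

The algebra $\gt{gl}_{b_1}$ acts on these pairs through quadratic elements $r(a)$ with constant coefficients. The algebra $\p'$ acts through $GL_{b_1}$-invariant quadratic elements $r(a)$ with coefficients in $\C(S)$. On both summands $r$ is a Lie homomorphism. So the elements $a-r(a)$ satisfy the relations of $\gt{gl}_{b_1}\oplus\p'$, commute with the Weyl pairs, and act on $S$ as before. Hence $\p\leadsto\p_{b_1}\oplus\p'$.

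{\bf 3.} Altogether,
\[
\q\leadsto\bigoplus_i\gt{gl}_{k_i}\oplus\bigoplus_j\p_{b_j}\oplus\gt{sp}_{2d},
\]
where $\un b$ and $d$ belong to the parabolic subalgebra of Step 2. Its graph has $d$ central circles. The part $b_j$ joins $b_j$ consecutive upper central arcs in symmetric pairs. So {\sf(iii)} says that $d\le1$ and all $b_j\le2$.

If {\sf(iii)} holds, then each summand satisfies the conjecture by~\cite{GK,AOV2}, as $\dim\p_2=7$. This gives {\sf(i)}, and {\sf(i)} implies {\sf(ii)} by Theorem~\ref{main}. If {\sf(iii)} fails, then some summand has a non-linear core, namely $\gt{sp}_{2d}$ or $\gt{so}(S)$ from Example~\ref{siegel}. By Theorem~\ref{main}, $D(\q)$ is not a skew field of differential operators, and {\sf(ii)} fails.
\end{proof}

\begin{ex}
If $\sum a_i=\sum b_j=n$, then there are no central arcs. So every seaweed in $\gt{gl}_n$ satisfies the conjecture. The graph of $\p_3=\q_3(\varnothing\mid3)$ has no central circle, but its first and third central arcs lie on one cycle. So the conjecture fails for $\p_3$, which has dimension $15$ and index $1$.
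\end{ex}

{\bf Conclusion.} {\sf 1)} A semisimple Lie algebra is its own core, so Theorem~\ref{main} leaves only type {\sf A} in that case. This includes the theorem of~\cite{Pr}, with a proof that does not use~\cite{CKPR}.

{\sf 2)} Among the algebras for which $P(\q)$ is stably rational over $I$, linearity of the core is necessary and sufficient for the stable Gelfand--Kirillov conjecture. We do not prove that this rationality is itself necessary for $D(\q)$, as it is for $P(\q)$. Nor do we remove the word ``stably'' in general.

{\sf 3)} Theorem~\ref{main} applies to the seaweeds in all simple Lie algebras. It would be interesting to express their cores through meander graphs in types {\sf B} and {\sf D}.

\end{document}
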